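\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\cm}{\mathcal{M}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ct}{\mathcal{M}^{ct}}
\newcommand{\mb}{\overline{\mathcal{M}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qu}[thm]{Question}

\title{On the codimension of Brill-Noether loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Brill-Noether locus $\cm^r_{d,g}$ consists of the smooth curves of genus $g$ that carry a linear series of degree $d$ and rank $r$. When $\rho = g-(r+1)(g-d+r)$ is negative, its expected codimension in $\cm_g$ is $-\rho$. A nonempty locus is known to have one component of this codimension when $\rho \geq -g+3$, but little is known about the other components once $\rho < -3$. This paper proves that every component has codimension at least $\frac12\min(-\rho,g-1)$. More generally, on the general member of any family of pointed curves of codimension $c \leq \frac12 g-1$, every linear series has adjusted Brill-Noether number at least $-2c$. The proof rests on a vanishing theorem that reaches beyond the range of Harer stability: the moduli space of pointed curves of compact type has no rational cohomology below degree $g$ relative to the divisor of elliptic tails. We conjecture that $-2c$ can be improved to $-c$.
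\end{abstract}

\section{Introduction}\label{intro}

We work over $\textbf{C}$. Moduli spaces are regarded as stacks, and cohomology has rational coefficients.

Let $\cm^r_{d,g} \subseteq \cm_g$ be the locus of curves that possess a $\fg^r_d$, that is, a linear series of degree $d$ and rank $r$. By the Brill-Noether theorem it is a proper subvariety exactly when the number
\begin{equation*}
\rho = \rho(g,r,d) = g-(r+1)(g-d+r)
\end{equation*}
is negative. In that case every component has codimension at most $-\rho$, by a theorem of Steffen \cite{S}. The opposite inequality is harder, because one must control components about which nothing is known in advance. Our main theorem gives a lower bound for all of them.

\begin{thm}\label{mainTheorem}
Suppose that $\rho<0$. Then every irreducible component of $\cm^r_{d,g}$ has codimension at least $\frac12\min(-\rho,\, g-1)$ in $\cm_g$.
\end{thm}

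So in the whole range $0>\rho \geq -g+1$, and for every $r$, all components have codimension between $-\frac12\rho$ and $-\rho$. We do not prove that the codimension equals $-\rho$. That statement can fail as soon as $-\rho = \frac12(g+3)$ (example \ref{conics}), and for $-\rho \leq \frac12 g+1$ we leave it as a conjecture.

Theorem \ref{mainTheorem} is a consequence of a statement about arbitrary families of pointed curves. Write $w^L(p)$ for the ramification weight of a linear series $L$ at a point $p$.

\begin{thm}\label{pointedTheorem}
Fix $r$ and $d$, and let $Z \subseteq \cm_{g,n}$ be an irreducible subvariety of codimension $c \leq \frac12 g-1$. If $(C,p_1,\cdots,p_n)$ is a general point of $Z$, then every $\fg^r_d$ $L$ on $C$ satisfies
\begin{equation*}
\rho(g,r,d) - \sum_{i=1}^n w^L(p_i) \geq -2c.
\end{equation*}
\end{thm}

This also bounds the dimension of $G^r_d(C)$ and the number of moduli of a Weierstrass point (corollary \ref{applications}).

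The proof is by induction on the genus, so $Z$ must be shown to degenerate in a prescribed way. The required input is topological. Let $\ct_{g,n}$ be the moduli space of stable curves of compact type, and let $\HH$ be the local system on it with fiber $H^1(C)$. An \emph{elliptic tail} is a component of genus $1$ with exactly one special point (node or marked point). Let $\Delta_1 \subseteq \ct_{g,n}$ be the locus of curves that have one.

\begin{thm}\label{vanishingTheorem}
For $n \geq 1$ and $k \geq 0$, the group $H^i(\ct_{g,n},\Delta_1;\HH^{\otimes k})$ vanishes for all $i< g-\frac12 k$.
\end{thm}

A version of this theorem shows that every subvariety of codimension less than $\frac12 g$ acquires an elliptic tail. If the tail is attached at a point that is determined by the rest of the curve, we forget that point. This lowers the codimension, at the price of a cusp whose position we no longer control. If the tail can be attached anywhere, an obstruction coming from projective connections lowers the codimension along a tail of genus $2$ instead. Finally, the effect of the uncontrolled cusps is bounded by a Wronskian computation on an elliptic curve.

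The paper is organized as follows. Section \ref{context} reviews earlier work and states a conjecture. Section \ref{vanishing} proves theorem \ref{vanishingTheorem}, and section \ref{tails} uses it to find elliptic tails. Section \ref{genusTwo} describes the obstruction. Section \ref{cusps} introduces the \textit{excess} of a linear series with cusps and bounds it in genus $1$ and $2$. Section \ref{induction} carries out the induction and proves theorems \ref{mainTheorem} and \ref{pointedTheorem}.

\section{Background and conjectures}\label{context}

Pflueger \cite{P13} asked where the Brill-Noether dimension estimate begins to fail as $\rho$ decreases, and constructed components of the expected dimension for $-\rho \leq \frac{r}{r+2}g-3r+3$. He later reached $-\rho \leq g-3$, and asymptotically further \cite{P23}; see also Teixidor i Bigas \cite{T}. These components are obtained by smoothing particular reducible curves. As \cite{P13} points out, such a method gives no information about the remaining components.

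Far less has been published on all components at once. Eisenbud and Harris \cite{EH89} showed that no component is a divisor when $\rho \leq -2$, and Edidin \cite{E} showed that all components have codimension at least $3$ when $\rho \leq -3$ and $g \geq 12$. For arbitrary $r$ these are the best published bounds that we know; see the recent survey \cite{V}. Both proofs show that any subvariety of small codimension meets a locus of reducible curves on which limit linear series can be analyzed, and we follow the same plan. Farkas \cite{Far} used it to study ramification at unassigned points.

The natural tool for this plan is Harer stability, which compares genus $g$ with genus $g-1$ in degrees below about $\frac23 g$. That slope is optimal \cite[Theorem B]{GKRW}, so stability says nothing about classes of codimension beyond $\frac13 g$. Theorem \ref{vanishingTheorem} has slope $1$. Its closest relative is Looijenga's theorem \cite{L} that $\ct_g$ has no homology below degree $g-1$ relative to its \emph{entire} boundary, and our induction over stable graphs is modeled on his. The new point is a sign argument that allows every boundary divisor except $\Delta_1$ to be discarded. This matters here because we must be able to keep almost all of the genus on one smooth component.

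The following example shows how much room is left in our theorems.

\begin{eg}\label{conics}
The $k$-gonal locus has codimension $g+2-2k$, and twice a $\fg^1_k$ gives a $\fg^2_{2k}$. If $g=4k-3$ with $k \geq 2$, then $-\rho(g,2,2k) = \frac12(g+3)$, while $\cm^2_{2k,g}$ has a component of codimension at most $\frac12(g+1)$. In codimension $g-2$ no bound linear in $g$ is possible, since hyperelliptic curves have linear series with $-\rho$ of order $\frac14 g^2$.
\end{eg}

We expect that the first of these examples marks the true transition.

\begin{conj}\label{sharp}
For $c \leq \frac12 g$, theorem \ref{pointedTheorem} holds with $-c$ in place of $-2c$. In particular, $\cm^r_{d,g}$ has pure codimension $-\rho$ when $0<-\rho \leq \frac12 g+1$.
\end{conj}

\begin{qu}
Fix $\varepsilon>0$. On the general member of a family of codimension at most $(1-\varepsilon)g$, is $-\rho$ bounded by a constant multiple of $g$ for all linear series?
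\end{qu}

\section{Cohomology relative to elliptic tails}\label{vanishing}

This section proves theorem \ref{vanishingTheorem} for a class of sheaves that is large enough for induction. We assume $n \geq 1$ throughout. The letter $j$ always denotes the inclusion of a moduli space of smooth curves into a partial compactification.

For a stable tree $\Gamma$, the product $\cm_\Gamma = \prod_v \cm_{g_v,n_v}$ is a finite \'etale cover of a stratum of $\ct_{g,n}$. Each vertex $v$ carries a local system $\HH_v$, and $\HH$ pulls back to $\bigoplus_v \HH_v$.

\begin{defn}
Let $\cf$ be a sheaf on $\ct_{g,n}$ that is locally constant of finite rank on each stratum. Say that $\cf$ has \emph{level at most $k$} if, for every $\Gamma$, each composition factor of its pullback to $\cm_\Gamma$ is a summand of a product $\bigotimes_v \HH_v^{\otimes k_v}$ satisfying one of the following conditions.
\begin{itemize}
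\item The exponent $k_v$ is odd for some elliptic tail $v$.
\item Twice the number of elliptic tails, plus the sum of $k_v$ over the other vertices, is at most $k$.
\end{itemize}
\end{defn}

These products are semisimple, and the condition is preserved by subquotients and extensions. If $Y$ is a union of closed strata containing $\Delta_1$, let $\HH^k_Y$ be the extension by zero of $\HH^{\otimes k}$ from the complement of $Y$. It has level at most $k$, so theorem \ref{vanishingTheorem} is a special case of the following.

\begin{prop}\label{level}
If $\cf$ has level at most $k$, where $k \geq 0$, then $H^i(\ct_{g,n},\cf)=0$ whenever $2i+k<2g$.
\end{prop}

We first record how the level behaves under two kinds of direct image.

\begin{lemma}\label{forget}
Let $\pi: \ct_{g,n+1} \rightarrow \ct_{g,n}$ forget the last point. If $\cf$ has level at most $k$, then $R^q\pi_*\cf$ has level at most $k+q$.
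\end{lemma}

\begin{proof}
Since $\pi$ is proper, we may filter by strata and consider the direct image with compact supports of a product $\bigotimes \HH_v^{\otimes k_v}$ on $\cm_\Gamma$. Let $v$ be the vertex carrying the last point. If $(g_v,n_v)=(0,3)$, then $v$ is contracted and the other factors are unchanged. Otherwise the fiber is a punctured curve. Its $H^0_c$ vanishes, its $H^1_c$ is an extension of $\HH_v$ by a trivial system, and its $H^2_c$ is trivial. This proves the claim unless $v$ becomes an elliptic tail, that is, unless $(g_v,n_v)=(1,2)$. In that case the contribution of $v$ changes from $k_v$ to $2$, which is an increase of at most $q$ unless $q=1$ and $k_v=0$. But then the new exponent is odd, because $H^1_c = \HH_v$.
\end{proof}

\begin{lemma}\label{open}
Let $(g,n) \neq (1,1)$, and let $Y$ be a union of boundary divisors of $\ct_{g,n}$ containing $\Delta_1$. Let $u: X \rightarrow \ct_{g,n}$ be the complement of a union of other boundary divisors. Then $u_*u^*\HH^k_Y = \HH^k_Y$, and for $q>0$ the sheaf $R^qu_*u^*\HH^k_Y$ is supported on the boundary and has level at most $k$.
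\end{lemma}

\begin{proof}
The boundary has normal crossings. By the K\"unneth formula, the pullback of $R^qu_*u^*\HH^k_Y$ to $\cm_\Gamma$ is $\HH^k_Y \otimes \bigwedge^q \textbf{Q}^s$, where $s$ is the number of edges of $\Gamma$ that correspond to deleted divisors.
\end{proof}

\begin{proof}[Proof of proposition \ref{level}]
We use induction on $3g-3+n$. There is nothing to prove if $g=0$. On $\cm_{1,1}$, the elliptic involution acts by $-1$ on the composition factors of a sheaf of level at most $1$, so its cohomology vanishes. Assume from now on that $g \geq 1$ and $(g,n) \neq (1,1)$.

\textit{Reduction to an open set.} A sheaf supported on the boundary is built, by taking extensions and summands, from direct images of sheaves $\boxtimes_v\, j_!\HH_v^{\otimes k_v}$ under the finite maps $\prod_v \ct_{g_v,n_v} \rightarrow \ct_{g,n}$. The proposition holds for these by induction and the K\"unneth formula. It therefore suffices to treat $j_!\VV$, where $\VV = \HH^{\otimes k}$.

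Let $u: U \rightarrow \ct_{g,n}$ be the open set of curves all of whose nodes lie on elliptic tails. By lemma \ref{open}, the cone of $j_!\VV \rightarrow Ru_*u^*j_!\VV$ has cohomology sheaves in nonnegative degrees, supported on the boundary and of level at most $k$. So it suffices to show that $H^i(U,j_!\VV)=0$ for $2i+k<2g$.

\textit{Comparison with $\mb_{g,n}$.} By Harer \cite{Har}, the mapping class group has virtual cohomological dimension $4g-4+n$. By duality, $H^i(\mb_{g,n},j_!\VV) = H^i_c(\cm_{g,n},\VV)$ vanishes for $i<2g-2+n$, and in particular for $i<g$.

Call a node of a stable curve \emph{small} if it cuts off an unmarked subcurve of arithmetic genus $1$. By stability this subcurve is irreducible. Let $\iota: X_\Gamma \rightarrow \mb_{g,n}$ be the locus of curves whose dual graph becomes $\Gamma$ when the small nodes are smoothed. These loci stratify $\mb_{g,n}$, and the open one is $U$. By the local cohomology sequence, it is enough to prove that for every $\Gamma$ with a nonempty edge set $E$,
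\begin{equation}\label{localVanishing}
H^i(X_\Gamma, \iota^! j_!\VV) = 0 \quad \mbox{ when } 2i+k<2g+2.
\end{equation}

We have $X_\Gamma = (\prod_v X_v)/\textrm{Aut}\,\Gamma$. Here $X_v \subseteq \ct_{g_v,n_v}$ is the open set where each node cuts off either an elliptic tail, or a rational component marked by just the two branches of a loop at $v$. No vertex of $\Gamma$ has type $(1,1)$. By lemma \ref{open} and induction,
\begin{equation}\label{vertexVanishing}
H^i(X_v, j_!\HH_v^{\otimes k_v}) = 0 \quad \mbox{ when } 2i+k_v<2g_v.
\end{equation}

Near a point of $\mb_{g,n}$ the system $\VV$ is an iterated extension of constant systems. The K\"unneth formula then shows that $\iota^!j_!\VV$ has zero stalks at curves with a small node, and that its cohomology sheaves are $j_!H^q(\textbf{Z}^E,\VV)$ in degrees $|E|+q$, for $q \geq 0$. Here $\textbf{Z}^E$ acts by Dehn twists, and the action of $\textrm{Aut}\,\Gamma$ is twisted by the sign of its action on $E$. The system $\HH$ has a filtration with quotients $H^1(\Gamma)$, $\bigoplus \HH_v$ and $H_1(\Gamma)$. So the composition factors of $H^q(\textbf{Z}^E,\VV)$ are summands of products $\bigotimes \HH_v^{\otimes k_v}$ with $\sum k_v \leq k$. If $\Gamma$ has $s$ vertices, then $|E|+\sum g_v = g+s-1$. By (\ref{vertexVanishing}), the $q$th sheaf contributes only to degrees $i$ with $2i+k \geq 2(g+s-1+q)$. This is enough for (\ref{localVanishing}) unless $s=1$ and $q=0$.

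\textit{The case of one vertex.} Let the vertex $v$ have type $(h,m)$, where $h=g-|E|$. Let $\sigma$ exchange the two branches of one loop; it acts trivially on $E$. As a $\sigma$-equivariant system, each composition factor of $H^0(\textbf{Z}^E,\VV)$ is a summand either of $\HH_v^{\otimes k}$, or of some $\HH_v^{\otimes l}$ with $l<k$, in the second case possibly twisted by a sign. So (\ref{localVanishing}) follows from this claim:
\begin{center}
\textit{$H^i(X_v,j_!\HH_v^{\otimes l})$ vanishes for $2i+l<2h+1$, and has no $\sigma$-invariants for $2i+l<2h+2$.}
\end{center}

If $h=0$, the claim concerns only $H^0$. This vanishes because $m \geq 4$, so that $X_v$ contains singular curves. Let $h \geq 1$, and let $Y \subseteq \ct_{h,m}$ be the union of the boundary divisors that meet $X_v$. By lemma \ref{open} and induction, the higher direct images from $X_v$ contribute only when $2i+l \geq 2h+2$. So we may replace the group in the claim by $H^i(\ct_{h,m},\HH^l_Y)$.

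Let $\pi: \ct_{h,m} \rightarrow \ct_{h,m-2}$ forget the two points exchanged by $\sigma$. By lemma \ref{forget}, $R^q\pi_*\HH^l_Y$ has level at most $l+q$, so by induction it contributes only when $2i+l \geq 2h+q$. It remains to see that this sheaf vanishes for $q=0$, and that $\sigma$ acts on it by $-1$ for $q=1$.

Its stalk at a curve $C$ is $H^1(C)^{\otimes l} \otimes H^q(F, F \cap Y)$, where $F = \pi^{-1}(C)$. The fiber $F$ is connected, and $H^1(F) = H^1(C) \oplus H^1(C)$. The set $F \cap Y$ contains the copy of $C$ on which the two points coincide. Each of its other pieces is the locus where both points stay off a given elliptic or rational tail of $C$; such a locus is connected and meets this copy of $C$. Hence $F \cap Y$ is connected and nonempty. Therefore $H^0(F,F \cap Y)=0$, and $H^1(F,F\cap Y)$ injects into the kernel of the sum $H^1(C) \oplus H^1(C) \rightarrow H^1(C)$. On this kernel $\sigma$ acts by $-1$.
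\end{proof}

\section{Elliptic tails in a subvariety}\label{tails}

To apply the previous section to a subvariety, we need to know that its class is nonzero. We detect it with Faber's class $\lambda_g\lambda_{g-1}$, where $\lambda_i$ is the $i$th Chern class of the Hodge bundle $\EE$.

\begin{lemma}\label{nonzero}
Let $g \geq 3$, and let $Z \subseteq \cm_g$ be closed and irreducible of codimension $c \leq g-2$. Then $[Z] \neq 0$ in $H^{2c}(\cm_g)$.
\end{lemma}

\begin{proof}
If $[Z]=0$, then the class of the closure $\overline{Z} \subseteq \mb_g$ is pushed forward from the normalization of the boundary \cite[8.2.8]{D}, where $\lambda_g\lambda_{g-1}$ vanishes \cite{Fab}. So it suffices to show that $\int_{\overline{Z}} \lambda_g\lambda_{g-1}H^{g-2-c}>0$ for an ample class $H$. On a resolution of a finite cover of $\overline{Z}$ with unipotent monodromy, the Chern forms of the Hodge metric define currents that represent the Chern classes \cite[5.23]{CKS}. Applying this to $c_{2g-1}(\EE \oplus \EE) = 2\lambda_g\lambda_{g-1}$, we may compute the integral with Chern forms on $Z$.

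Let $C$ be a smooth point of $Z$, and let $\omega_1, \cdots, \omega_g$ be an orthonormal basis of $H^0(K_C)$. Regard quadratic differentials as cotangent vectors to $\cm_g$. Up to a constant, the curvature matrix of $\EE$ has entries $\sum_l (\omega_a\omega_l) \wedge \overline{(\omega_b\omega_l)}$. Expanding its principal minors shows that the $i$th Chern form is a positive multiple of the average, over unit vectors $v \in H^0(K_C)$ and subsets $I$ of size $i$, of the semipositive forms attached to the decomposable vectors $\bigwedge_{a \in I} (\omega_a v)$. So the integrand is nonnegative. It is positive at $C$ if, for some $v$ and $v'$, the space
\begin{equation*}
Q = vH^0(K_C)+v'H^0(K_C)
\end{equation*}
has dimension $2g-1$ and meets the conormal space $N$ of $Z$ only in zero.

If $C$ is not hyperelliptic, let $v,v'$ span $H^0(K_C(-D))$ for a general effective divisor $D$ of degree $g-2$. The base-point-free pencil trick gives $\dim Q=2g-1$. Every element of $Q$ vanishes on $D$, and no nonzero element of $N$ does, since $\dim N \leq g-2$. If the general point of $Z$ is hyperelliptic, then $Z$ is the hyperelliptic locus. In that case take $v,v'$ without common zeros; the involution acts by $1$ on $Q$ and by $-1$ on $N$.
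\end{proof}

\begin{defn}
A curve in $\ct_{g,n}$, where $g \geq 2$ and $n \geq 1$, is \emph{star-shaped} if each node cuts off either an elliptic tail or a subcurve of genus $0$. The one component that lies in none of these subcurves is its \emph{core}.
\end{defn}

Star-shaped curves form an open set, the complement of a union of boundary divisors.

\begin{prop}\label{existence}
Let $g \geq 3$ and $n \geq 1$, and let $Z \subseteq \cm_{g,n}$ be irreducible of codimension $c<\frac12 g$. Then the closure of $Z$ contains a star-shaped curve with an elliptic tail.
\end{prop}

\begin{proof}
Let $X$ be the set of star-shaped curves, and let $Z'$ be the closure of $Z$ in $X$. By lemma \ref{open} and proposition \ref{level}, $H^{2c}(X, X \cap \Delta_1)=0$. If $Z'$ misses $\Delta_1$, its class lifts to this group and therefore vanishes. But $X \setminus \Delta_1$ is the space of curves with rational tails, which is projective over $\cm_g$. Multiplying $[Z']$ by a suitable power of a relatively ample class and pushing forward gives a positive multiple of the class of the image of $Z'$. This contradicts lemma \ref{nonzero}.
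\end{proof}

\section{Tails of genus two}\label{genusTwo}

The purpose of this section is to show that a subvariety cannot be indifferent both to elliptic tails and to tails of genus $2$. The argument was suggested by Keel's proof \cite{K} that the cotangent line on $\mb_{g,1}$ is not semiample in characteristic $0$, which uses a first-order obstruction of a similar kind.

Fix a curve $X_0 \in \ct_{h,n}$ and a point $p$ of $X_0$ that is not special, and write $x=(X_0,p)$. The \emph{Schiffer variation} $\xi_p$ is the first-order deformation of $X_0$ given by the vector field $z^{-1}\partial_z$ on a small circle around $p$. Its pairing with a quadratic differential is the value of that differential at $p$.

Attaching tails at $p$ gives a closed subset $K = \{x\} \times \ct_{2,1}$ of $\ct_{h+2,n}$. Let $\Delta_2$ be the branch of the boundary along $K$ on which the node at $p$ persists. Call a point of $\ct_{2,1}$ a \emph{fork} if its marked point lies on a rational component, which then carries two elliptic tails.

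\begin{prop}\label{obstruction}
Let $B$ be a germ of a submanifold of $\ct_{h,n}$ at $X_0$, of codimension $c$. Let $A$ be a closed analytic subset of pure codimension $c$ in a neighborhood of $K$, which meets $K$. Assume the following.
\begin{enumerate}
\item Every curve in $A \cap \Delta_2$ is obtained by attaching a tail to a curve in $B$.
\item Near each point $(x,\mbox{fork})$, every curve in $A$ that retains both elliptic tails of the fork is obtained by attaching them to a curve in $B$.
\end{enumerate}
Then $\xi_p$ is tangent to $B$.
\end{prop}

\begin{proof}
Choose coordinates $(u,v)$ on $\ct_{h,n}$ with $B=\{u=0\}$, and a relative coordinate $\zeta$ on the universal curve near $p$. From now on let $p$ denote the variable value of $\zeta$ at the point of attachment, and put $z=\zeta-p$. Locally on $\ct_{2,1}$, with coordinates $y$, choose a coordinate $w$ centered at the marked point of the tail. Plumbing by $zw=t$ gives a chart $(u,v,p,y,t)$ on $\ct_{h+2,n}$.

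\textit{Change of chart.} Rescaling $w$ only rescales $t$. Now let $\tilde{w} = w+aw^2+bw^3+\cdots$, and consider the curve with coordinates $(\tilde u,\tilde v,\tilde p,\tilde y,\tilde t)$ in the chart defined by $\tilde{w}$. If $z'=\tilde{t}/w$, then on the gluing circle
\begin{equation*}
z = z'-a\tilde{t}+(a^2-b)\tilde{t}^2/z'+O(\tilde{t}^3).
\end{equation*}
So this curve is plumbed by $z'w=\tilde t$, after the point of attachment has been translated by $-a\tilde t$ and the genus $h$ curve has undergone a Schiffer variation. On the new genus $h$ curve, $z'$ differs from the standard coordinate by $O(\tilde t^2)$. Correcting this changes $\tilde{t}$ and the gluing of the tail by $O(\tilde t^3)$. Hence
\begin{equation}\label{transition}
\begin{aligned}
(u,v) &= (\tilde u,\tilde v)+(a^2-b)\tilde t^2\xi_p+O(\tilde t^3), &\qquad p &= \tilde p-a\tilde t+O(\tilde t^2),\\
y &= \tilde y+O(\tilde t^2), & t &= \tilde t+O(\tilde t^3),
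\end{aligned}
\end{equation}
for a suitable choice of the sign of $\xi_p$.

\textit{The trace.} By the first assumption and a dimension count, $A \cap \{t=0\}$ is equal to $\{u=t=0\}$ near $K$. So in each chart $A$ is a branched cover of the $(v,p,y,t)$-space. Its degree $N$ is the multiplicity of this intersection, and is the same in all charts. Let $f$ be one of the coordinates $u$, and write its trace as $F_1t+F_2t^2+\cdots$, where the $F_i$ are holomorphic in $(v,p,y)$. Near a general point of $\{t=0\}$, each branch of $f$ is a Puiseux series in $t$ without constant term. Substituting (\ref{transition}) and summing over the branches gives
\begin{equation*}
\tilde F_1 = F_1, \qquad \tilde F_2 = F_2 - a\,\partial_pF_1 + N(b-a^2)\,\xi_p(f).
\end{equation*}
By continuity these identities hold everywhere. As the marked point moves over a smooth curve of genus $2$, $F_1\,dw$ is thus a holomorphic differential invariant under the hyperelliptic involution. So $F_1=0$.

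Suppose that $\xi_p(f) \neq 0$. The Schwarzian derivative of $\tilde w$ with respect to $w$ is $6(b-a^2)$ at the origin. So along $K$ a constant multiple $S$ of $F_2$ is a projective connection at the marked point, depending holomorphically on the point of $\ct_{2,1}$.

At a fork, take $w$ to be a M\"obius coordinate on the rational component. The plumbed curve is then exactly the curve $(u,v)$ with two elliptic tails attached near $p$. By the second assumption, $u=0$ at all such points of $A$. Therefore $S=0$ in this coordinate.

\textit{The contradiction.} Locally on $\ct_2$, a symplectic basis of homology determines the Bergman projective connection $S_B$. We use two standard facts \cite{Fay,Y}. First, $S_B$ extends holomorphically over curves of compact type, where it is the Bergman connection of the component containing the marked point. In particular it vanishes at a fork in a M\"obius coordinate. Second, under a change of basis $S_B$ changes by a fixed nonzero multiple of $d\log\det(C\tau+D)$, where $\tau$ is the period matrix and quadratic differentials are identified with $1$-forms on moduli.

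The difference $S-S_B$ is a section of $\omega^{\otimes 2}$ on the universal curve, that is, a $1$-form on an open set of $\ct_2$ with logarithmic poles along the boundary. Its residue is given by its value at the node, which is the point of the universal curve corresponding to a fork. This value is zero, so the form is holomorphic. Since the functions $\det(C\tau+D)$ are transition functions for $\det \EE$, a multiple of these forms defines a holomorphic connection on $\det\EE$ over $\ct_2$. This is impossible. The coarse space of $\ct_2$ is that of $\mathcal{A}_2$, whose Satake boundary has codimension $2$, so it contains complete curves, and $\det\EE$ has positive degree on them. Hence $\xi_p(f)=0$ for every coordinate $f$ among the $u$.
\end{proof}

\section{Linear series with cusps}\label{cusps}

This section defines the quantity that is carried through the induction and bounds it on tails. Fix $r \geq 1$ and $d$. For a $\fg^r_d$ $L$ on a smooth curve $C$ of genus $h$, let $a_0(x) < \cdots < a_r(x)$ be the vanishing sequence at $x$, let $\alpha_i(x)=a_i(x)-i$, and let $w(x)=\sum\alpha_i(x)$. By the Pl\"ucker formula, the ramification divisor $R(L)=\sum w(x)\,x$ has degree $\rho(h,r,d)+r(r+2)h$.

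\begin{defn}
Let $p_1,\cdots,p_n$ be marked points of $C$, and let $D$ be an effective divisor disjoint from them. Say that $L$ is \emph{cuspidal along} $D$ if every subseries $L'$ of rank $i$ satisfies $R(L') \geq iD$. Equivalently, $\alpha_0(x)+\cdots+\alpha_i(x) \geq i \cdot \textrm{mult}_x D$ for all $x$ and $i$. In this case the \emph{excess} of $L$ is
\begin{equation*}
e(L,D) = \sum_{i=1}^n w(p_i) + r\deg D-\rho(h,r,d).
\end{equation*}
\end{defn}

Call the part of $R(L)-rD$ away from the marked points the \emph{free ramification}. The excess is $r(r+2)h$ minus its degree. In particular, the excess is never positive in genus $0$.

Suppose that a one-parameter family of such data degenerates to a pointed curve $X$ of compact type. After a base change and the insertion of rational chains at the nodes, $L$ tends to a refined limit linear series, and no ramification point tends to a node \cite[2.5, 2.6]{EH86}. We always make this modification. For a component $Y$ of $X$, marked at its special points, let $L^Y$ be the aspect on $Y$, and let $D^Y$ be the part of the limit of $D$ at the non-special points of $Y$.

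\begin{lemma}\label{specialize}
Each $L^Y$ is cuspidal along $D^Y$, and $e(L,D) \leq \sum_Y e(L^Y,D^Y)$.
\end{lemma}

\begin{proof}
Every subseries of $L^Y$ is the $Y$-aspect of a subseries of $L$, and away from the nodes its Wronskian is the limit of the Wronskians. This gives the first statement. It also shows that the free ramification of each $L^Y$ is a limit of free ramification of $L$, which gives the second.
\end{proof}

The next lemma is the source of the factor $2$ in our theorems. The Pl\"ucker formula alone gives a bound that grows with $r$. To remove this dependence, we use a Wronskian taken at two conjugate points.

\begin{lemma}\label{elliptic}
Let $E$ be a smooth curve of genus $1$ with one marked point $p$. If $L$ is cuspidal along $D$, then $e(L,D) \leq 2\deg D$.
\end{lemma}

\begin{proof}
Put $a=r+1$, $m=\deg D$ and $\delta_x = \textrm{mult}_x D$. Let $\iota$ be the involution of $E$ that fixes $p$, and let $q_1,q_2,q_3$ be its other fixed points. For $0 \leq l \leq \frac12 a$, let $\Theta_l(x)$ be the determinant of the map that takes a section of $L$ to its first $l$ Taylor coefficients at $x$ and its first $a-l$ Taylor coefficients at $\iota x$. This is a section of a line bundle of degree $ad$ on $E$, and $\Theta_0$ is not identically zero. Choose $l$ maximal with $\Theta_l \not\equiv 0$, and put $t=a-2l$.

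At a fixed point $q$, use a coordinate $z$ with $\iota z=-z$ and a basis of sections of orders $a_i(q)$. This shows that $\Theta_l$ vanishes at $q$ to order at least $w(q)+l(a-l)$. At any other point $x$, Laplace expansion shows that it vanishes to order at least $(l-1)\delta_x+(a-l-1)\delta_{\iota x}$. Since $4l(a-l)=a^2-t^2$, we obtain
\begin{equation*}
ad \geq w(p)+\sum_s w(q_s) + a^2-t^2+(a-2)\Big(m-\sum_s\delta_{q_s}\Big).
\end{equation*}
Now $e(L,D) = w(p)+(a-1)m-(ad-a^2+1)$, so
\begin{equation*}
e(L,D) \leq m+\sum_s \delta_{q_s} + (t^2-1) - \sum_s \big(w(q_s)-(a-3)\delta_{q_s}\big).
\end{equation*}
It therefore suffices to prove that at each $q=q_s$, with $\delta=\delta_q$,
\begin{equation}\label{fixedPoint}
w(q)-(a-3)\delta \geq \tfrac13(t^2-1).
\end{equation}

First we claim that $\left|\sum_i(-1)^{a_i(q)}\right| \geq t$. Suppose that $l' \leq \frac12 a$ of the $a_i(q)$ have one parity and $a-l'$ have the other. Consider a linear combination of the monomials $z^{a_i(q)}$ that vanishes to order $l'$ at $1$ and to order $a-l'$ at $-1$. Its even and odd parts both vanish to order $l'$ at $1$. A nonzero polynomial with at most $N$ terms has no nonzero root of multiplicity $N$. So the part with $l'$ terms is zero, and then so is the other part. This says that the leading coefficient of $\Theta_{l'}$ at $q$ is nonzero. Hence $l \geq l'$, which is the claim.

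Next let $\beta_i=\alpha_i(q)-\delta$. Let $i_0$ be the number of negative $\beta_i$, let $-N_-$ be their sum, and let $N_+$ be the sum of the others. Cuspidality gives $N_- \leq \delta$, so
\begin{equation*}
w(q)-(a-3)\delta = 3\delta-N_-+N_+ \geq 2N_-+N_+.
\end{equation*}
Put $b_i=\beta_i+i-i_0$, and let $t_-$ and $t_+$ be the sums of $(-1)^{b_i}$ over $i<i_0$ and $i \geq i_0$. By the claim, $|t_-+t_+| \geq t$. A set of $\mu$ even and $\nu$ odd nonnegative integers has sum at least
\begin{equation*}
\mu(\mu-1)+\nu^2 = \tbinom{\mu+\nu}{2}+\tfrac12(\mu-\nu)(\mu-\nu-1).
\end{equation*}
Applied to $\{b_i: i \geq i_0\}$ and to $\{-1-b_i: i<i_0\}$, this gives $N_+ \geq \frac12t_+(t_+-1)$ and $N_- \geq \frac12t_-(t_-+1)$. By the Cauchy-Schwarz inequality,
\begin{equation*}
2N_-+N_+ \geq (t_-+\tfrac12)^2+\tfrac12(t_+-\tfrac12)^2-\tfrac38 \geq \tfrac13t^2-\tfrac38.
\end{equation*}
So the integer $3(2N_-+N_+)$ is at least $t^2-1$, which proves (\ref{fixedPoint}).
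\end{proof}

\begin{remark}
Equality holds for $D=q_1+q_2+q_3$ and the $\fg^3_6$ spanned by $1,\wp,\wp^2,\wp^3$. The proof shows that $e(L,D) \leq \deg D$ when $D$ avoids the points $q_s$. So the only obstacle to obtaining the bound $-c$ in theorem \ref{pointedTheorem} by our method is the possibility of cusps in special position on a tail.
\end{remark}

\begin{lemma}\label{clifford}
In the situation of lemma \ref{specialize}, let $T \subseteq X$ be an unmarked subcurve of genus $2$ that meets the rest of $X$ in a single node $p$. If $\nu \leq 1$ points of $D$ tend to $T \setminus \{p\}$, then $\sum_{Y \subseteq T} e(L^Y,D^Y) \leq 2\nu+1$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the genus of $T$ plus $\nu$. Since the limit series is refined, the sum is equal to $w(p)-\rho(\kappa,r,d)$, where the weight is taken on $T$. We show, for $T$ of any genus, that
\begin{equation}\label{cliffordBound}
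d-a_{r-i}(p) \geq \min(2i,\, i+\kappa) \quad \mbox{ for } 0 \leq i \leq r.
\end{equation}
Summing over $i$ gives $w(p)-\rho(\kappa,r,d) \leq \binom{\kappa}{2}$, which is $2\nu+1$ in our case.

Use induction on the number of components. Let $Y$ be the component of $T$ containing $p$, of genus $\gamma$. Let $x_s$ run over its other nodes and the support of $D^Y$. Let $\kappa_s$ be the value of $\kappa$ for the subcurve attached at $x_s$, or $1$ if $x_s \in D^Y$. By induction and the compatibility condition, or by cuspidality, $a_l(x_s) \geq 2l$ for $l \leq \min(r,\kappa_s)$. Choose $0 \leq l_s \leq \kappa_s$ with sum $l=\min(i,\kappa-\gamma)$. At least $i-l+1$ independent sections of $L^Y$ vanish on the divisor $a_{r-i}(p)\,p+\sum 2l_sx_s$. By Clifford's theorem and Riemann-Roch, $d-a_{r-i}(p)-2l \geq \min(2(i-l),\, i-l+\gamma)$. This gives (\ref{cliffordBound}).
\end{proof}

\section{Families of small codimension}\label{induction}

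Theorem \ref{pointedTheorem} is the case $k=0$ of the following statement, in which cusps at arbitrary points are allowed.

\begin{prop}\label{mainProp}
Let $n \geq 1$ and $k \geq 0$, and let $B \subseteq \cm_{h,n}$ be irreducible of codimension at most $c$. Assume that $c=0$ or that $h \geq 2c+k+2$. Then on a general curve in $B$, every $\fg^r_d$ $L$ that is cuspidal along a divisor $D$ of degree at most $k$ satisfies $e(L,D) \leq 2(c+k)$.
\end{prop}

Before giving the proof, we deduce the results of the introduction.

\begin{proof}[Proof of theorems \ref{pointedTheorem} and \ref{mainTheorem}]
Theorem \ref{pointedTheorem} is trivial for $r=0$. For $r \geq 1$ take $k=0$ in the proposition, first passing to the preimage of $Z$ in $\cm_{g,1}$ if $n=0$. Now let a component of $\cm^r_{d,g}$ have codimension $c$. Either $2c \geq g-1$, or theorem \ref{pointedTheorem} applies and gives $2c \geq -\rho$.
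\end{proof}

\begin{cor}\label{applications}
\begin{enumerate}
\item If $C$ is general in a subvariety of $\cm_g$ of codimension $c \leq \frac12g-1$, then $G^r_d(C)$ is empty or has dimension at most $\rho+2c$.
\item Every component of the locus in $\cm_{g,1}$ of Weierstrass points with a given semigroup of weight $w$ has codimension at least $\frac12\min(w,g-1)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Fix a general point $p \in C$, and normalize the Poincar\'e bundle at $p$. The tautological bundle $\mathcal{S}$ on $G^r_d(C)$ comes from a Grassmannian of a Picard bundle, whose dual is ample \cite[VII.2]{ACGH}. So $\det \mathcal{S}^\vee$ is ample. On the locus where $w^L(p) \geq i$, the $i$th Taylor coefficient of the Wronskian at $p$ is a section of $\det \mathcal{S}^\vee$ that vanishes exactly where $w^L(p)>i$. Hence some $L$ has $w^L(p) \geq \dim G^r_d(C)$, and theorem \ref{pointedTheorem} applies.

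(2) Apply theorem \ref{pointedTheorem} to the canonical series, for which $\rho=0$.
\end{proof}

\begin{proof}[Proof of proposition \ref{mainProp}]
We use induction on $h$. We may assume that $B$ has codimension exactly $c$, and we replace it by its closure in $\ct_{h,n}$. Let $e$ be the largest excess that occurs on a general curve in $B$. After decreasing $k$, there is a closed irreducible subvariety $W$ of the $k$th fiber power of the universal curve, mapping onto $B$, whose general point is a smooth curve with a divisor $D$ for which the excess $e$ is attained. The map $W \rightarrow B$ is proper, and lemma \ref{specialize} bounds $e$ at any point of $W$.

If $B$ contains a curve whose components are all rational or elliptic tails, then lemma \ref{elliptic} gives $e \leq 2k$. This settles the case $c=0$. So assume that $c \geq 1$, whence $h \geq 4$, and that $B$ contains no such curve.

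We will use the inductive hypothesis in the following form. Suppose that $W$ contains a family of curves $X' \cup T$, where $T$ is a tail of total excess at most $\epsilon$, and $X'$ is star-shaped with $\ell$ nodes and sweeps out a set of codimension at most $c'$ in $\ct_{h',n+1}$. Suppose that $k'$ points of $D$ lie on $X'$ away from its $n+1$ marked points. Then
\begin{equation}\label{reduce}
h'+\ell \geq 2c'+k'+2 \quad \Longrightarrow \quad e \leq \epsilon+2(c'+k').
\end{equation}
Indeed, the core of $X'$ has genus at least $h'-\ell$ and, marked at its special points, moves in codimension at most $c'-\ell$. So the inductive hypothesis applies to the core, and lemma \ref{elliptic} applies to the elliptic tails of $X'$. If $T$ is an elliptic tail or a fork, we can take $\epsilon=2(k-k')$.

\textit{Step 1: one elliptic tail.} The preimage of $B$ in $\ct_{h-1,n+1} \times \cm_{1,1}$ has pure codimension $c$. Let $V$ be any component of it that contains a star-shaped curve; there is one by proposition \ref{existence}. Lift the general point $X' \cup T$ of $V$ to $W$. If $X'$ has a node, or if $k'<k$, then (\ref{reduce}) finishes the proof. So assume that $X'$ is smooth and that all of $D$ lies at its non-special points.

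Let $q$ be the point of attachment, and let $L'$ be the aspect on $X'$. The aspect on $T$ has $a_{r-1} \leq d-2$ at the node, so $L'$ has $a_1(q) \geq 2$. Thus $L'$ is cuspidal along $D+q$. Regard $X'$ as an $n$-pointed curve. Since $\rho(h-1,r,d)=\rho(h,r,d)+r$ and the weights at the marked points can only increase, $e \leq e(L',D+q)$. If the image of $V$ in $\ct_{h-1,n}$ has codimension less than $c$, the inductive hypothesis with $(h-1,c-1,k+1)$ in place of $(h,c,k)$ finishes the proof.

We may therefore assume that every such $V$ is the full preimage of a subvariety of $\ct_{h-1,n}$ of codimension $c$ that meets the interior. In particular:
\begin{itemize}
\item[($\ast$)] An elliptic tail of a star-shaped curve in $B$ can be removed and attached again at any point, even at a node, without leaving $B$.
\end{itemize}

\textit{Step 2: forks.} Let $S \subseteq \ct_{h-2,n+1}$ be the constructible set of star-shaped curves that give a curve in $B$ when some fork is attached at the last point. If $S$ has codimension less than $c$, then (\ref{reduce}) finishes the proof. So assume that it does not.

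Let $B_1 \subseteq \ct_{h-1,n}$ be one of the subvarieties from step 1. Since $2c<h-1$, proposition \ref{existence} gives a component $V_1$ of the preimage of $B_1$ in $\ct_{h-2,n+1} \times \cm_{1,1}$ whose general member is star-shaped. Let $B_2$ be the closure of its image in $\ct_{h-2,n+1}$. Attaching an elliptic tail at the node of the given tail produces a fork. So $B_2$ is a component of the closure of $S$, and it has codimension $c$.

Let $x=(X_0,p)$ be a general point of $B_2$. The point $p$ lies on the core, which has positive genus. Attaching elliptic tails at $p$ and at a second point of the core gives a star-shaped curve in $B$. By ($\ast$) we can move the first tail to any non-special point $p'$ of the core, and then move the second to its node. Hence $(X_0,p') \in S$. It follows that near $x$ the set $B_2$ is the preimage of a submanifold $B_0 \subseteq \ct_{h-2,n}$ of codimension $c$.

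\textit{Step 3: tails of genus two.} Consider the points of $W$ that lie over curves $X' \cup T$, with $X'$ star-shaped and $T \in \ct_{2,1}$. Let $\nu$ be the number of points of $D$ on $T$, including those at the node. It is upper semicontinuous, so the subset $G$ where $\nu \leq 1$ is open in this locus. Let $K = \{x\} \times \ct_{2,1}$, and let $F$ be its preimage in $W$. In each of the following cases (\ref{reduce}) finishes the proof.
\begin{itemize}
\item The image of $G$ in $\ct_{h-2,n+1}$ has codimension less than $c$. Here $c'=c-1$ and $k' \leq k-\nu$, and $\epsilon = 2\nu+1$ by lemma \ref{clifford}.
\item For general $x$, some point of $F$ has $\nu \geq 2$, and either $T$ is a fork or at most one point of $D$ lies on $T$ away from the node. Here $c'=c$ and $k' \leq k-\nu$, and $\epsilon = 2\nu$ by lemma \ref{elliptic} or lemma \ref{clifford}.
\end{itemize}

Assume that neither case occurs. Then $F \cap G$ is nonempty, since it contains the points over forks. It is also closed in $F$, since a limit of points of $G$ has at most one point of $D$ on $T$ away from the node. As $W \rightarrow \ct_{h,n}$ is proper, the preimage of a small neighborhood of $K$ is a disjoint union of a neighborhood of $F \cap G$ and a neighborhood of $F \setminus G$. Let $A$ be the image of the first of these. It is a closed analytic set of pure codimension $c$ that meets $K$.

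We check the hypotheses of proposition \ref{obstruction} for $A$ and $B_0$. The set $A \cap \Delta_2$ lies in the image of $G$. The projection of that image to $\ct_{h-2,n+1}$ has codimension at least $c$, so near the general point $x$ it is contained in $B_2$. This is the first hypothesis. For the second, a curve in $A \setminus \Delta_2$ near a fork that retains both elliptic tails is star-shaped. By ($\ast$), moving one tail to the node of the other gives a point of $S$ near $x$, and hence a point of $B_2$.

So the Schiffer variation at a general point of the core of $X_0$ is tangent to $B_0$. These variations span the tangent space to the moduli space of the pointed core, because a nonzero quadratic differential does not vanish at a general point. Therefore the cores of the curves in $B_2$ are general pointed curves. The case $c=0$ applies to them, and lemma \ref{elliptic} applies to the fork and to the other elliptic tails. This gives $e \leq 2k$ and completes the induction.
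\end{proof}

\end{document}
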